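# The optimal volume condition for Kähler spectral gaps and the stability of Dirichlet forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which integrability conditions on the volume form of a Kähler metric force a uniform spectral gap, and which make the eigenvalues weakly continuous functions of the volume form. In dimension $n\ge2$, a bound in $L(\log L)^p$ gives a gap if and only if $p\ge n$, and gives continuity if and only if $p>n$. In particular, the eigenvalue bound of Guo–Phong–Song–Sturm holds at the critical exponent, where Kähler potentials are no longer uniformly bounded. Continuity follows from a comparison of the Dirichlet forms of any two cohomologous Kähler metrics. This comparison rests on the Hodge index inequality, and its error depends only on Aubin's functional $I$.

**Contents.** 1. Introduction. 2. The general question. 3. Estimates for Dirichlet forms. 4. Spectral consequences.

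## 1. Introduction

In this article we find the exact integrability conditions under which the volume form of a Kähler metric controls its Laplace spectrum. We begin with the known estimates. Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n\ge 2$. For a Kähler form $\alpha$, let $\mu_\alpha=f_\alpha\mu_\omega$ be its volume form, normalized to have mass one. Let $0=\lambda_0(\alpha)<\lambda_1(\alpha)\le\cdots$ be the eigenvalues of its Laplacian, and put
$$\mathrm{Ent}_p(\alpha)=\int_X f_\alpha\log^p(e+f_\alpha)\,d\mu_\omega .$$

Guo, Phong, Song and Sturm [GPSS1, GPSS2] showed that a bound on $\mathrm{Ent}_p$ with $p>n$ can replace a lower bound on the Ricci curvature in estimates for the Green's function, the diameter, the Sobolev constant and the eigenvalues. Their auxiliary lower bound on $f_\alpha$ was removed in [GT, V, GPSS3]. Sharper estimates for densities in $L^{1+\epsilon}$ are in [ZZ], and a short proof of the Sobolev inequality is in [S]. Guedj, Guenancia and Zeriahi [GGZ] lowered the integrability in the Green's function estimate to $L(\log L)^n(\log\log L)^q$ with $q>2n$. Each of these hypotheses implies that the Kähler potentials are uniformly bounded, by Kołodziej's theorem [K].

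Less is known about convergence of the eigenvalues. It holds under measured Gromov–Hausdorff convergence with a lower Ricci bound [CC]. On Riemann surfaces, where the Dirichlet form does not depend on the metric, Liu [L] compares eigenvalues through Kähler potentials. In higher dimension the first variation of $\lambda_k$ was computed in [AJK]. It pairs the variation of the potential with an $L^1$ function, so it is suited to potentials that converge uniformly.

We treat all integrability conditions at once. Write $|Y|=\mu_\omega(Y)$. A *gauge* is a nondecreasing function $\Phi:[0,1]\to[0,\infty)$ such that $\Phi(t)/t$ is nonincreasing and $\Phi(t)\ge2t$. Define
$$\mathcal W(\Phi)=\{\alpha\in[\omega]\text{ Kähler}:\ \mu_\alpha(Y)\le\Phi(|Y|)\text{ for all Borel }Y\subseteq X\}.$$
A family of Kähler forms is *spectrally continuous* if, along every sequence in it whose volume forms converge weakly, each $\lambda_k$ has a finite limit.

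**Question 1.1.** Let $\Phi$ be a gauge.

1. (Gap) When is $\lambda_1$ bounded away from zero on $\mathcal W(\Phi)$?
2. (Continuity) When is $\mathcal W(\Phi)$ spectrally continuous?

Both answers depend only on the number
$$\ell(\Phi)=\limsup_{t\to0}\ \Phi(t)\,\bigl(\log\tfrac1t\bigr)^n .$$

**Theorem 1.2** (Proposition 2.5, Theorems 4.1 and 4.4). *Let $\Phi$ be a gauge.*

1. *$\inf_{\mathcal W(\Phi)}\lambda_1>0$ if and only if $\ell(\Phi)<\infty$.*
2. *$\mathcal W(\Phi)$ is spectrally continuous if and only if $\ell(\Phi)=0$. In that case $\inf_{\mathcal W(\Phi)}\lambda_k\to\infty$ as $k\to\infty$.*

The lower bound in (1) is uniform when the Kähler class varies in a bounded set, even if its volume tends to zero. For entropy bounds we obtain the following.

**Corollary 1.3** (proved in §4.2). *Let $p>0$ and $K>\mathrm{Ent}_p(\omega)$. The Kähler forms in $[\omega]$ with $\mathrm{Ent}_p\le K$ have a uniform spectral gap if and only if $p\ge n$. They form a spectrally continuous family if and only if $p>n$.*

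We prove continuity by comparing the Dirichlet forms $\mathcal E_\alpha$ and $\mathcal E_\beta$ of two metrics $\alpha$ and $\beta=\alpha+dd^cu$. The error is measured by Aubin's functional
$$I(\alpha,\beta)=\int_Xu\,(d\mu_\alpha-d\mu_\beta),$$
which defines the strong topology of [BBEGZ]. The comparison requires no bound on curvature, densities or potentials.

**Proposition 1.4** (Proposition 3.4). *Let $0<\delta\le1$ and $I(\alpha,\beta)\le\delta^{14}$. There is a linear map $T:C^\infty(X)\to C^\infty(X)$ such that, whenever $|g|\le1$,*

1. *$|Tg|\le1$ and $\mathcal E_\beta(Tg)\le\mathcal E_\alpha(g)+2n\delta$;*
2. *for every $1$-Lipschitz function $F$ on $[-1,1]$,*
$$\Bigl|\int F(Tg)\,d\mu_\beta-\int F(g)\,d\mu_\alpha\Bigr|\le2n\delta\,\bigl(\mathcal E_\alpha(g)+2n\delta\bigr)^{1/2}.$$

**Remark 1.5.** Both parts of Theorem 1.2 reach beyond bounded potentials. The local potential $-\log\log(-\log|z|^2)$ is unbounded. It gives the ball of radius $r$ a volume comparable to $(\log\frac1r\,\log\log\frac1r)^{-n}$, which corresponds to $\ell=0$. The necessity statements concern the whole family $\mathcal W(\Phi)$. We do not characterize the individual metrics that have a large gap.

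### 1.1. Methods

For the gap we prove a Faber–Krahn inequality. Given a set $G$, we solve an auxiliary Monge–Ampère equation that concentrates the volume on $G$, and we apply the arithmetic–geometric mean inequality. This device comes from [ChC, GPT, GPSS1]. We do not use an $L^\infty$ estimate for the solution. It is enough to bound the solution outside a set whose measure is a small multiple of that of $G$. The resulting error is absorbed by Maz'ya's dyadic truncation, in the form used in [BCLS].

For Proposition 1.4 we replace $\alpha$ by $\beta$ one factor at a time, alternating between the measure and the Dirichlet form. Changing the measure takes one integration by parts. Changing the Dirichlet form amounts to showing that two resolvents $a,b$ of the same bounded function are close. For this we apply the Hodge index inequality to the form $b\beta-a\alpha$, which is not closed. The idea of correcting a non-closed form by a $dd^c$-exact one before using that inequality appears in Buchdahl's work on surfaces [B].

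### 1.2. Notation

- All functions are real valued, and $dd^c=i\partial\bar\partial$.
- (Laplacian) We put $L_\alpha g=dd^cg\wedge\alpha^{n-1}/\alpha^n$. The $\lambda_k(\alpha)$ are the eigenvalues of $-L_\alpha$. The Riemannian Laplacian is $2nL_\alpha$.
- (Dirichlet form) We put $\langle dg,dh\rangle=dg\wedge d^ch\wedge\alpha^{n-1}/\alpha^n$ and $\mathcal E_\alpha(g,h)=\int\langle dg,dh\rangle\,d\mu_\alpha=-\int gL_\alpha h\,d\mu_\alpha$. We write $\mathcal E_\alpha(g)=\mathcal E_\alpha(g,g)$.
- (Min-max) $\lambda_k(\alpha)$ is the minimum, over $(k+1)$-dimensional spaces of Lipschitz functions, of the largest Rayleigh quotient $\mathcal E_\alpha(g)/\int g^2d\mu_\alpha$.
- For a smooth closed real $(1,1)$-form $\theta$, let $\mathcal H(\theta)$ be the set of smooth $u$ with $\theta+dd^cu>0$ and $\sup u=0$.

## 2. The general question

We first translate the condition on the gauge into a statement about potentials. We then show that the conditions of Theorem 1.2 are necessary. The following results are used throughout.

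**Theorem 2.1.**

1. *(Yau [Y]) Let $\alpha$ be Kähler and $\theta\in[\alpha]$. For every smooth $h>0$ with $\int h\,d\mu_\alpha=1$ there is $\psi\in\mathcal H(\theta)$ with $(\theta+dd^c\psi)^n=h\alpha^n$.*
2. *(Tian [T], see also [GZ]) For $B>0$ the set $\mathcal H(B\omega)$ is relatively compact in $L^1(\mu_\omega)$. There are $\kappa,C_0>0$ with $\int e^{-\kappa u}d\mu_\omega\le C_0$ for all $u\in\mathcal H(B\omega)$.*
3. *(Aleksandrov's inequality, see [Ti]) Let $\gamma$ be a positive definite $(1,1)$-form on $\mathbb C^n$, and let $\Omega$ be a product of $n-2$ such forms. If a real $(1,1)$-form $P$ satisfies $P\wedge\gamma\wedge\Omega=0$, then $P^2\wedge\Omega\le0$.*

**Definition 2.2** (Depth). For a Kähler form $\alpha$ and a smooth form $\theta\in[\alpha]$, let
$$M(s)=\inf\{t>0:\ \mu_\alpha(u<-t)\le s\text{ for all }u\in\mathcal H(\theta)\},\qquad D_\alpha(m)=\sup_{0<s\le m}s^{1/n}M(s).$$
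Any $\theta$ is allowed in Section 3. Elsewhere $\theta$ is the $\omega$-harmonic representative of $[\alpha]$, so that $\theta=\omega$ when $\alpha\in[\omega]$.

**Proposition 2.3.** *Assume that $\ell(\Phi)<\infty$.*

1. *For each $A>0$ there is a nondecreasing function $D:(0,\frac12]\to[0,\infty)$ such that $D_\alpha\le D$ whenever $\int\alpha\wedge\omega^{n-1}\le A$ and $\mu_\alpha(Y)\le\Phi(|Y|)$ for all $Y$. If $\ell(\Phi)=0$, then $D(m)\to0$ as $m\to0$.*
2. *If $\alpha_j,\beta_j\in\mathcal W(\Phi)$ and $\mu_{\alpha_j}-\mu_{\beta_j}\to0$ weakly, then $I(\alpha_j,\beta_j)\to0$.*

*Proof.* For (1), the classes in question form a bounded set, so $\theta\le B\omega$ with $B$ depending only on $(X,\omega,A)$. By Theorem 2.1(2), every $u\in\mathcal H(\theta)$ satisfies
$$\mu_\alpha(u<-t)\le\Psi(t):=\Phi\bigl(\min(1,C_0e^{-\kappa t})\bigr).$$
For each $b>\ell(\Phi)$ there is $t_b$ with $\Psi(t)\le b(\kappa t)^{-n}$ for $t\ge t_b$. Hence $M(s)\le\max(t_b,(b/s)^{1/n}/\kappa)$. We may take
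$$D(m)=\inf_{b>\ell(\Phi)}\max\bigl(t_bm^{1/n},\,b^{1/n}/\kappa\bigr).$$

For (2), it suffices to show that $\int u\,(d\mu_{\alpha_j}-d\mu_{\beta_j})\to0$ uniformly in $u\in\mathcal H(\omega)$. Fix $\eta>0$. Since $n\ge2$, there is $R$ with $\int_R^\infty\Psi<\eta$. Choose $\sigma>0$ with $R\Phi(\sigma)<\eta$, and put $u_R=\max(u,-R)$.

By compactness there are finitely many continuous functions $h:X\to[-R,0]$ such that each $u_R$ is within $\eta\sigma$ of one of them in $L^1(\mu_\omega)$. For that $h$ we have $|\{|u_R-h|>\eta\}|\le\sigma$. Therefore every $\alpha\in\mathcal W(\Phi)$ satisfies
$$\int|u-h|\,d\mu_\alpha\le\int_R^\infty\Psi+\eta+R\Phi(\sigma)\le3\eta .$$
Weak convergence, applied to the finitely many $h$, finishes the proof. ∎

The next construction is a variant of the radial examples used to test diameter bounds, for instance in [GGZ].

**Example 2.4** (A long neck). Take coordinates $z$ centred at a point $x\in X$, with balls $B_r$ and $\omega_0=dd^c|z|^2$. Let $\zeta$ be a smooth cutoff supported in the unit ball and equal to $1$ on $\{|z|\le\frac12\}$. For small $\epsilon>0$ and $N\ge2$, put $\rho^2=C_1\epsilon$, $r=\rho e^{-N}$ and
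$$\alpha=\alpha_{\epsilon,N}=\omega+\epsilon\,dd^c\Bigl(\zeta(z/\rho)\log\frac{|z|^2+r^2}{\rho^2}\Bigr).$$
Below, $C$ denotes constants independent of $\epsilon$ and $N$. The added form is positive on $B_{\rho/2}$ and is $O(\epsilon/\rho^2)$ elsewhere, so $\alpha$ is Kähler once $C_1$ is fixed large enough. Moreover,
$$\alpha\le\frac{C\epsilon\,\omega_0}{|z|^2+r^2}\ \text{ on }B_\rho,\qquad\alpha\ge\frac{\epsilon\,\omega_0}{4r^2}\ \text{ on }B_r,\qquad\alpha=\omega\ \text{ outside }B_\rho .$$
Stokes' theorem gives $\mu_\alpha(B_\rho)=|B_\rho|$. Thus
$$\epsilon^n/C\le\mu_\alpha(B_r)\le\mu_\alpha(B_\rho)\le C\epsilon^n,\qquad f_\alpha\le Ce^{2nN}.\tag{2.1}$$

Let $w$ be equal to $1$ on $B_r$, equal to $0$ outside $B_{\rho/2}$, and affine in $\log|z|$ in between. Then
$$\mathcal E_\alpha(w)\le\frac{C\epsilon^{n-1}}{N^2}\int_{r<|z|<\rho}\frac{\omega_0^n}{|z|^{2n}}\le\frac{C\epsilon^{n-1}}N .$$
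So $w$ has Rayleigh quotient at most $C/(\epsilon N)$. This has two consequences.

(a) The support of $w$ has measure at most $\frac12$, so its variance is at least $\frac12\int w^2d\mu_\alpha$. Hence $\lambda_1(\alpha_{\epsilon,N})\le C/(\epsilon N)$.

(b) Let $\alpha_j=\alpha_{\epsilon_j,N_j}$ with $\epsilon_j\to0$ and $\inf_j\epsilon_jN_j>0$. Then no family containing $\omega$ and all the $\alpha_j$ is spectrally continuous.

To prove (b), let $\Lambda$ bound the Rayleigh quotients of the functions $w_j$. Choose $k$ with $\lambda_k(\omega)>\max(\Lambda,\lambda_{k-1}(\omega))$. Smooth functions vanishing near $x$ are dense in $W^{1,2}(X)$. So there is a $k$-dimensional space of them on which the Rayleigh quotient of $\omega$ is at most some $\lambda'<\lambda_k(\omega)$. For large $j$ these functions vanish on $B_{\rho_j}$. Adding $w_j$ to the space gives $\lambda_k(\alpha_j)\le\max(\lambda',\Lambda)<\lambda_k(\omega)$. Since $\mu_{\alpha_j}\to\mu_\omega$, the sequence $\alpha_1,\omega,\alpha_2,\omega,\dots$ contradicts spectral continuity.

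**Proposition 2.5.** *If $\ell(\Phi)>0$, then $\mathcal W(\Phi)$ is not spectrally continuous. If $\ell(\Phi)=\infty$, then $\inf_{\mathcal W(\Phi)}\lambda_1=0$.*

*Proof.* Put $t=\epsilon^ne^{-2nN}$. By (2.1) there is a constant $C_2$ with
$$\mu_{\alpha_{\epsilon,N}}(Y)\le|Y|+C_2\epsilon^n\min(1,|Y|/t).$$
A gauge satisfies both $\Phi(|Y|)\ge2|Y|$ and $\Phi(|Y|)\ge\Phi(t)\min(1,|Y|/t)$. Hence $\alpha_{\epsilon,N}\in\mathcal W(\Phi)$ as soon as $2C_2\epsilon^n\le\Phi(t)$.

Let $0<b<\ell(\Phi)$, and choose $t_j\to0$ with $\Phi(t_j)\log^n(1/t_j)\ge b$. Set $\epsilon_j=(b/2C_2)^{1/n}/\log(1/t_j)$, and define $N_j$ by $t_j=\epsilon_j^ne^{-2nN_j}$. Then $\alpha_{\epsilon_j,N_j}\in\mathcal W(\Phi)$ for large $j$, and $\epsilon_jN_j\to(b/2C_2)^{1/n}/2n$. The first claim follows from Example 2.4(b). The second follows from Example 2.4(a) on letting $b\to\infty$. ∎

## 3. Estimates for Dirichlet forms

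The results of this section hold on every connected compact Kähler manifold of dimension $n\ge2$. Their constants depend only on $n$.

### 3.1. The case of one metric

Fix a Kähler form $\alpha$ and $\theta\in[\alpha]$. We drop $\alpha$ from the notation $\mu_\alpha$, $L_\alpha$, $\mathcal E_\alpha$.

**Lemma 3.1.** *Let $0<m\le\frac12$ and $0<\sigma<1$. Let $w$ be a Lipschitz function vanishing outside a compact set $G$ with $\mu(G)\le m$. Then*
$$\int w^2d\mu\le12n\,m^{1/n}M(\sigma m)\,\mathcal E(w)+26n\,\sigma m\,\|w\|_\infty^2 .$$

*Proof.* We may assume $\|w\|_\infty=1$. Write $\alpha=\theta+dd^c\varphi$ with $\varphi\in\mathcal H(\theta)$. Since $G$ is compact, there is a smooth $h>0$ with $\int h\,d\mu=1$ and $h\ge3/(4m)$ on $G$. Take $\psi$ as in Theorem 2.1(1), and put $v=\psi-\varphi$. The arithmetic–geometric mean inequality gives $1+Lv\ge h^{1/n}$. Since $(3/4)^{1/n}-(1/2)^{1/n}\ge1/(4n)$, we obtain
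$$Lv\ge-1\ \text{ on }X,\qquad Lv\ge\frac{m^{-1/n}}{4n}\ \text{ on }G.\tag{3.1}$$

Let $t>M(\sigma m)$. We have $\{v>t\}\subseteq\{\varphi<-t\}$ and $\{v<-t\}\subseteq\{\psi<-t\}$, so each of these sets has measure at most $\sigma m$. The first inequality in (3.1) then gives
$$\int_{t<v<2t}|dv|^2d\mu=-\int\min\bigl((v-t)_+,t\bigr)\,Lv\,d\mu\le t\sigma m.\tag{3.2}$$

Define a Lipschitz function $\chi\ge0$ by
$$\chi(s)=\frac1{2t-s}\ \ (s\le t),\qquad\chi(s)=\frac{(2t-s)_+}{t^2}\ \ (s\ge t).$$
The function $\chi^2-\chi'$ vanishes outside $[t,2t]$ and is at most $2/t^2$ on $(t,2t)$. Integrating by parts and using (3.2),
$$
\begin{aligned}
\int w^2\chi(v)Lv\,d\mu&=-\int\bigl(2w\chi(v)\langle dw,dv\rangle+w^2\chi'(v)|dv|^2\bigr)d\mu\\
&\le\mathcal E(w)+\int w^2(\chi^2-\chi')(v)\,|dv|^2d\mu\ \le\ \mathcal E(w)+\frac{2\sigma m}t .
\end{aligned}
$$
The integrand on the left is nonnegative, and $\chi\ge1/(3t)$ on $[-t,t]$. By the second inequality in (3.1), the left side is therefore at least
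$$\frac{m^{-1/n}}{12nt}\Bigl(\int w^2d\mu-2\sigma m\Bigr).$$
Rearranging and letting $t$ decrease to $M(\sigma m)$ proves the lemma. ∎

**Proposition 3.2** (Faber–Krahn inequality). *If $w$ is Lipschitz and $\mu(w\ne0)\le m\le\frac12$, then*
$$\int w^2d\mu\le10^4\,n\,D_\alpha(m)\,\mathcal E(w).$$

*Proof.* Replacing $w$ by $|w|$, we assume $w\ge0$. For $k\in\mathbb Z$ put
$$m_k=\mu(w\ge2^k),\qquad w_k=\min\bigl((w-2^k)_+,2^k\bigr).$$
Let $\sigma=1/(208n)$, so that $\sigma^{-1/n}\le21$. If $m_k>0$, then $m_k^{1/n}M(\sigma m_k)\le21D_\alpha(m)$. Lemma 3.1 with $G=\{w\ge2^k\}$ gives
$$4^km_{k+1}\le\int w_k^2\,d\mu\le252\,nD_\alpha(m)\,\mathcal E(w_k)+\tfrac18\,4^km_k .$$
This also holds when $m_k=0$.

The sum $Z=\sum_k4^km_k$ is finite, and $\sum_k\mathcal E(w_k)=\mathcal E(w)$. Summing over $k$ yields $Z/4\le252\,nD_\alpha(m)\mathcal E(w)+Z/8$. We conclude because $\int w^2d\mu\le\sum_k4^{k+1}(m_k-m_{k+1})=3Z$. ∎

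### 3.2. The case of two metrics

Let $\alpha$ and $\beta=\alpha+dd^cu$ be Kähler forms, and write $I=I(\alpha,\beta)$. In this subsection all integrals of $(n,n)$-forms are divided by $\int\alpha^n$. Put
$$\nu_j=\alpha^{n-j}\wedge\beta^j\quad(0\le j\le n),\qquad\mathcal E_j(g,h)=\int dg\wedge d^ch\wedge\alpha^{n-1-j}\wedge\beta^j\quad(0\le j<n).$$
Each $\nu_j$ has mass one, $\mathcal E_0=\mathcal E_\alpha$ and $\mathcal E_{n-1}=\mathcal E_\beta$. Stokes' theorem gives
$$\int h\,(\nu_j-\nu_{j+1})=\mathcal E_j(h,u),\qquad I=\sum_{j=0}^{n-1}\mathcal E_j(u).\tag{3.3}$$

We will use the following standard fact. Let $\Theta$ be a product of $n-1$ Kähler forms, $\nu$ a smooth positive volume form, and $\tau>0$. For smooth $g$, the elliptic equation $\tau\,dd^ca\wedge\Theta=(a-g)\nu$ has a unique smooth solution $a$. It satisfies $\|a\|_\infty\le\|g\|_\infty$ by the maximum principle.

**Lemma 3.3** (Comparison of resolvents). *Let $1\le j\le n-1$ and $\Omega=\alpha^{n-1-j}\wedge\beta^{j-1}$. Let $g$ be smooth with $|g|\le1$, and let $a,b$ solve*
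$$\tau\,dd^ca\wedge\alpha\wedge\Omega=(a-g)\nu_j,\qquad\tau\,dd^cb\wedge\beta\wedge\Omega=(b-g)\nu_j .$$
*Then*
$$\int(a-b)^2\nu_j\le3\Bigl(\frac I{2\tau}\Bigr)^{1/2}+\frac I{4\tau}.$$

*Proof.* We have $|a|,|b|\le1$. Multiplying the two equations by $a$ and $b$ respectively gives
$$\tau\mathcal E_{j-1}(a)=\int a(g-a)\nu_j\le\tfrac14,\qquad\tau\mathcal E_j(b)=\int b(g-b)\nu_j\le\tfrac14.\tag{3.4}$$

Put $\gamma=\alpha+\beta$ and $S=b\beta-a\alpha$. Let $U$ solve
$$\tau\,dd^cU\wedge\gamma\wedge\Omega=U\gamma^2\wedge\Omega+S\wedge\gamma\wedge\Omega.\tag{3.5}$$
Since $-\gamma\le S\le\gamma$, we have $|U|\le1$. The form $P=S-\tau\,dd^cU+U\gamma$ satisfies $P\wedge\gamma\wedge\Omega=0$. By Theorem 2.1(3),
$$(S-\tau\,dd^cU)^2\wedge\Omega=(P-U\gamma)^2\wedge\Omega\le U^2\gamma^2\wedge\Omega .$$

We integrate this inequality. Stokes' theorem gives $\int(dd^cU)^2\wedge\Omega=0$. Together with the equations for $a$ and $b$, it also gives $\tau\int S\wedge dd^cU\wedge\Omega=\int U(b-a)\nu_j$. Hence
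$$\int S^2\wedge\Omega\le\int U^2\gamma^2\wedge\Omega+2\int U(b-a)\nu_j.\tag{3.6}$$

Write $Q=\mathcal E_{j-1}(U)+\mathcal E_j(U)$. Multiplying (3.5) by $U$ and integrating gives
$$\int U^2\gamma^2\wedge\Omega=-\tau Q-\int U\,S\wedge\gamma\wedge\Omega .$$
From $\beta-\alpha=dd^cu$ we also have the pointwise identities
$$
\begin{aligned}
S\wedge\gamma&=2(b-a)\,\alpha\wedge\beta+(b\beta+a\alpha)\wedge dd^cu,\\
S^2&=(a-b)^2\,\alpha\wedge\beta+(b^2\beta-a^2\alpha)\wedge dd^cu .
\end{aligned}
$$
We substitute these three identities into (3.6), noting that $\alpha\wedge\beta\wedge\Omega=\nu_j$. The terms in $U(b-a)$ cancel, and an integration by parts leaves
$$\int(a-b)^2\nu_j+\tau Q\le\mathcal E_j(b^2+Ub,\,u)+\mathcal E_{j-1}(Ua-a^2,\,u).\tag{3.7}$$

Now $d(b^2+Ub)=(2b+U)\,db+b\,dU$ and $d(Ua-a^2)=(U-2a)\,da+a\,dU$. By Cauchy–Schwarz, (3.3) and (3.4), the right side of (3.7) is at most
$$I^{1/2}\Bigl(3\bigl(\mathcal E_{j-1}(a)+\mathcal E_j(b)\bigr)^{1/2}+Q^{1/2}\Bigr)\le3\Bigl(\frac I{2\tau}\Bigr)^{1/2}+\frac I{4\tau}+\tau Q .$$
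Subtracting $\tau Q$ proves the lemma. ∎

**Proposition 3.4.** *If $0<\delta\le1$ and $I\le\delta^{14}$, there is a linear map $T$ with properties (1) and (2) of Proposition 1.4.*

*Proof.* Take $\tau=\delta^2$, and let $R_j$ be the linear map $g\mapsto b$ of Lemma 3.3. For $|g|\le1$, that lemma gives $\|a-b\|\le2\delta^3$, with norms and inner products taken in $L^2(\nu_j)$.

The function $a$ minimizes $h\mapsto\|h-g\|^2+\tau\mathcal E_{j-1}(h)$. By (3.4) the minimum equals $\langle g,g-a\rangle$. Testing with $h=g$ shows that $\langle g,g-a\rangle\le\tau\mathcal E_{j-1}(g)$. Using (3.4) for $b$, we get
$$\|R_jg-g\|^2+\delta^2\mathcal E_j(R_jg)=\langle g,g-b\rangle\le\langle g,g-a\rangle+2\delta^3\le\delta^2\bigl(\mathcal E_{j-1}(g)+2\delta\bigr).\tag{3.8}$$

Set $g_0=g$, $g_j=R_jg_{j-1}$ and $Tg=g_{n-1}$. Put $E=\mathcal E_\alpha(g)+2n\delta$. By (3.8) and induction,
$$|g_j|\le1,\qquad\mathcal E_j(g_j)\le\mathcal E_\alpha(g)+2j\delta\le E,\qquad\|g_j-g_{j-1}\|_{L^2(\nu_j)}\le\delta E^{1/2}.$$
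This proves (1).

For (2), the last inequality gives $\bigl|\int(F(g_j)-F(g_{j-1}))\nu_j\bigr|\le\delta E^{1/2}$ for $1\le j\le n-1$. For $0\le j\le n-1$, (3.3) gives
$$\Bigl|\int F(g_j)(\nu_j-\nu_{j+1})\Bigr|=|\mathcal E_j(F(g_j),u)|\le(EI)^{1/2}\le\delta E^{1/2}.$$
These $2n-1$ steps lead from $\int F(g)\nu_0$ to $\int F(Tg)\nu_n$. ∎

## 4. Spectral consequences

### 4.1. The case $\ell(\Phi)<\infty$

**Theorem 4.1.** *Every Kähler form satisfies $\lambda_1(\alpha)^{-1}\le10^4\,nD_\alpha(\frac12)$. Consequently, if $\ell(\Phi)<\infty$, there is $c=c(X,\omega,A,\Phi)>0$ such that $\lambda_1(\alpha)\ge c$ whenever $\int\alpha\wedge\omega^{n-1}\le A$ and $\mu_\alpha(Y)\le\Phi(|Y|)$ for all $Y$.*

*Proof.* Let $g$ be smooth, with a median $g_*$ for $\mu_\alpha$. Apply Proposition 3.2 with $m=\frac12$ to $(g-g_*)_+$ and to $(g-g_*)_-$, and add the results. This gives
$$\operatorname{Var}_{\mu_\alpha}(g)\le\int(g-g_*)^2d\mu_\alpha\le10^4\,nD_\alpha(\tfrac12)\,\mathcal E_\alpha(g).$$
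The second assertion follows from Proposition 2.3(1). ∎

### 4.2. The case $\ell(\Phi)=0$

Fix a nondecreasing function $D:(0,\frac12]\to[0,\infty)$ with $D(m)\to0$ as $m\to0$. Proposition 3.4 concerns bounded functions, so we first approximate eigenfunctions by bounded ones.

**Lemma 4.2.** *Given $\Lambda,\sigma>0$, there is $R=R(n,D,\Lambda,\sigma)\ge2$ with the following property. Suppose $D_\alpha\le D$, and let $h$ be an eigenfunction of $\alpha$ with eigenvalue $\lambda\le\Lambda$ and norm one in $L^2(\mu_\alpha)$. Then there is a smooth $g$ with*
$$|g|\le R,\qquad\|h-g\|_{L^2(\mu_\alpha)}^2+\mathcal E_\alpha(h-g)\le\sigma^2 .$$

*Proof.* Let $h^R=\max(-R,\min(h,R))$ and $w=h-h^R$. Then $\mu_\alpha(w\ne0)\le R^{-2}$ and $\mathcal E_\alpha(w)\le\Lambda$. Proposition 3.2 gives $\|w\|^2\le10^4nD(R^{-2})\Lambda$. Also,
$$\mathcal E_\alpha(w)=\mathcal E_\alpha(h,w)=\lambda\int hw\,d\mu_\alpha\le\Lambda\|w\|.$$
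Both quantities tend to zero uniformly as $R\to\infty$. We take $g=e^{sL_\alpha}h^R$ with $s>0$ small. This preserves the bound $R$ and approximates $h^R$ in $W^{1,2}$. ∎

**Proposition 4.3.** *Given $k\ge1$ and $\Lambda,\eta>0$, there is $\iota=\iota(n,D,k,\Lambda,\eta)>0$ with the following property. If $\alpha,\beta$ are cohomologous Kähler forms with $D_\alpha\le D$, $\lambda_k(\alpha)\le\Lambda$ and $I(\alpha,\beta)\le\iota$, then*
$$\lambda_k(\beta)\le\lambda_k(\alpha)+\eta .$$

*Proof.* Let $0<\sigma<\frac14$. Apply Lemma 4.2, with a sufficiently small error, to orthonormal eigenfunctions for $\lambda_0(\alpha),\dots,\lambda_k(\alpha)$. We obtain smooth functions $g_0,\dots,g_k$ and a constant $R'=R'(n,D,k,\Lambda,\sigma)\ge1$ such that every $g=\sum c_ig_i$ with $\sum c_i^2=1$ satisfies
$$|g|\le R',\qquad\int g^2d\mu_\alpha\ge1-\sigma,\qquad\mathcal E_\alpha(g)\le\lambda_k(\alpha)+\sigma .$$

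Apply Proposition 3.4 to $g/R'$, with $F(s)=s^2/2$. If $\delta$ is small enough in terms of $n,R',\Lambda,\sigma$, and $I(\alpha,\beta)\le\delta^{14}$, we get
$$\int(Tg)^2d\mu_\beta\ge1-2\sigma,\qquad\mathcal E_\beta(Tg)\le\lambda_k(\alpha)+2\sigma .$$
In particular $Tg_0,\dots,Tg_k$ are linearly independent. By min-max, $\lambda_k(\beta)\le(\lambda_k(\alpha)+2\sigma)/(1-2\sigma)$. It remains to choose $\sigma$ small in terms of $\Lambda$ and $\eta$. ∎

The next theorem completes the proof of Theorem 1.2.

**Theorem 4.4.** *If $\ell(\Phi)=0$, then $\mathcal W(\Phi)$ is spectrally continuous, and $\inf_{\mathcal W(\Phi)}\lambda_k\to\infty$ as $k\to\infty$.*

*Proof.* Let $D$ be given by Proposition 2.3(1). Suppose that $\alpha_j\in\mathcal W(\Phi)$ and $\mu_{\alpha_j}\to\mu$ weakly.

We first show that $\lambda_k(\alpha_j)$ is bounded. Every open set $Y$ satisfies $\mu(Y)\le\Phi(|Y|)$, so $\mu$ has no atoms. Hence there are smooth functions $w_0,\dots,w_k$ with disjoint supports and $\int w_i^2d\mu>0$. Choose $C$ with $dw_i\wedge d^cw_i\le C\omega$. Since $\alpha_j\in[\omega]$, we have $\mathcal E_{\alpha_j}(w_i)\le C$ for all $j$, and min-max gives the bound.

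By Proposition 2.3(2), $I(\alpha_i,\alpha_j)\to0$ as $i,j\to\infty$. Proposition 4.3, applied in both orders, shows that $\lambda_k(\alpha_j)$ is a Cauchy sequence.

For the second assertion, fix $\Lambda$ and $\alpha\in\mathcal W(\Phi)$. Let $h_1,\dots,h_q$ be orthonormal eigenfunctions of $\alpha$ with eigenvalues at most $\Lambda$. We must bound $q$ independently of $\alpha$. Lemma 4.2 with $\sigma=\frac15$ gives smooth $g_i$ with
$$|g_i|\le R,\qquad\mathcal E_\alpha(g_i)\le2\Lambda+1,\qquad\|g_i-g_{i'}\|_{L^2(\mu_\alpha)}\ge1\quad(i\ne i').$$
Apply Proposition 3.4 to $g_i/R$ and to $(g_i-g_{i'})/2R$. There is $\iota=\iota(n,R,\Lambda)>0$ such that $I(\alpha,\beta)\le\iota$ implies
$$|Tg_i|\le R,\qquad\mathcal E_\beta(Tg_i)\le2\Lambda+2,\qquad\|Tg_i-Tg_{i'}\|_{L^2(\mu_\beta)}\ge\tfrac12\quad(i\ne i').$$
By Rellich's theorem on $(X,\beta)$, the number $q$ is then bounded in terms of $\beta$, $R$ and $\Lambda$.

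Finally, there is a finite set of forms $\beta\in\mathcal W(\Phi)$ such that every $\alpha\in\mathcal W(\Phi)$ has $I(\alpha,\beta)\le\iota$ for one of them. Otherwise there would be a sequence in $\mathcal W(\Phi)$ with $I>\iota$ on all pairs of distinct terms. A subsequence with weakly convergent volume forms would then contradict Proposition 2.3(2). ∎

*Proof of Corollary 1.3.* Let
$$\Phi(t)=2t+\sup\{\mu_\alpha(Y):\ |Y|\le t,\ \mathrm{Ent}_p(\alpha)\le K\}.$$
For each $\alpha$ the function $t\mapsto\sup_{|Y|\le t}\mu_\alpha(Y)$ is concave, nondecreasing and zero at $0$. Hence $\Phi$ is a gauge. Splitting $Y$ according to whether $f_\alpha\le t^{-1/2}$ gives
$$\Phi(t)\le2t+t^{1/2}+K\bigl(\tfrac12\log\tfrac1t\bigr)^{-p}\qquad(0<t<1).$$
So $\ell(\Phi)<\infty$ for $p=n$, and $\ell(\Phi)=0$ for $p>n$. Theorems 4.1 and 4.4 give the positive statements.

Conversely, (2.1) gives $\mathrm{Ent}_p(\alpha_{\epsilon,N})\le\mathrm{Ent}_p(\omega)+C\epsilon^nN^p$. Take $\epsilon=cN^{-p/n}$, with $c>0$ small enough that this bound is at most $K$, and let $N\to\infty$. If $p<n$, then $\epsilon N\to\infty$, so $\lambda_1\to0$ by Example 2.4(a). If $p\le n$, then $\epsilon N\ge c$, so spectral continuity fails by Example 2.4(b). ∎

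**Remark 4.5.** For $p>n$ the same computation gives $D_\alpha(m)\le Cm^{1/n-1/p}$. By the equivalence of Faber–Krahn and Sobolev inequalities [BCLS], Proposition 3.2 then recovers the uniform Sobolev inequality of [GPSS2, GT, S]. We claim no novelty for that inequality.
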